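\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{utt}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lm}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}

\title{On the number of simplices carrying a product of cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
{\footnotesize
It is proved that every triangulation of the $n$-dimensional torus has more than $(2\sqrt n/e)^n$ simplices of dimension $n$.
This confirms the superexponential growth predicted by Avvakumov and Karasev; the earlier lower bounds were exponential.
The same bound holds for every finite simplicial complex with a non-zero product of $n$ real cohomology classes of degree one.
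The product is computed as an intersection of displaced dual cycles, and the displacement is chosen by minimizing an energy.
As an application, the systolic inequality for Riemannian tori is proved with a constant of order $\sqrt n\log n$.
This order is optimal up to the logarithm.
}

\paragraph{1. Introduction.}
Let $X$ be a simplicial complex of dimension $n$.
We extend a real $0$-cochain on $X$ to a function affine on every simplex.
Let $b=(b_1,\dots,b_n)\colon X\to\R^n$ be a proper map made of $n$ such functions.
In general position the hypersurface $\{b_i=0\}$ is dual to a $1$-cocycle, whose value on an edge is the intersection number of the edge with the hypersurface.
The product of these $n$ cocycles is represented by the finite set $b^{-1}(0)$.
A bounded displacement of $b$ moves this set and preserves the cohomology class of the product.

We show that the displacement can be chosen so that all the intersection points lie in large simplices.
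If every vertex belongs to at most $d$ simplices of dimension $n$, then a displacement of size about $1/2$ suffices to make the image of every simplex meeting $b^{-1}(0)$ have volume at least about $1/d$.
A simplex in the unit cube has volume at most $1/\kappa_n$, where
\begin{equation}\label{kappa}
\kappa_n=\frac{2^n\,n!}{(n+1)^{(n+1)/2}}>\left(\frac{2\sqrt n}{e}\right)^{n}.
\end{equation}
A comparison of the two volumes shows that a non-zero product forces $d\geq\kappa_n$, provided that $b$ varies slowly.

The number $\kappa_n$ is the classical lower bound for the size of a linear triangulation of the cube, see \cite[Theorem 1]{Gl}.
The volume argument behind that bound does not apply directly to a triangulation of the torus $T^n=\R^n/\Z^n$, whose simplices may be curved and may wind around the torus many times.
The lower bounds known for the number of $n$-simplices of a triangulated torus are surveyed by S.~Avvakumov and R.~Karasev \cite{AK}.
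The $g$-theorem for manifolds gives about $4^n$.
For simplicial cell complexes and for periodic triangulations of $\R^n$ it is proved in \cite{AK} that this number is at least the tensor rank of the determinant, which gives about $e^n$.
Avvakumov and Karasev suggest that the true growth is superexponential.
We prove that it is.
The triangulation of W.~K\"uhnel and G.~Lassmann \cite{KL} has $(2^{n+1}-1)\,n!$ simplices of dimension $n$, so the minimal number is $n^{\Theta(n)}$.

The bound also has a Riemannian consequence.
Let $\sys M$ be the length of a shortest non-contractible loop in $M$.
M.~Gromov \cite{Gr} proved that $\sys M\leq C_n(\vol M)^{1/n}$ for a class of $n$-manifolds containing the tori.
By the Minkowski--Hlawka theorem, flat tori require $C_n\geq c\sqrt n$.
The best upper bounds known to us, including those proved specially for tori, are linear in $n$ \cite{Gu,Nak,Nab}.
For tori we obtain $C_n=O(\sqrt n\log n)$.

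The main theorems (Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}) are stated in \S2 and proved in \S\S3--5 respectively.

The method combines two ideas.
One, the displacement of dual cycles, resembles a construction of B.~Kazarnovskii \cite{Kaz}.
He multiplies cocycles in a polyhedral complex by intersecting dual cycles after a generic shift.
The shift is a free parameter which changes the product only by a coboundary, and the $n$-th power of the vector-valued cocycle of edges is $n!$ times the volume.
Our parameter is a vector at every vertex instead of a single vector, and we optimize over it.
(Random coboundaries were added to cocycles in \cite{AK} to obtain the bound $2^n$.)
The other idea is the descent of R.~Schoen and S.-T.~Yau \cite{SY} along stable minimal hypersurfaces, with the volume reweighted by a first eigenfunction at each step.
L.~Guth \cite{Gu} adapted such a descent to the systole.
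In place of the area we use an energy on cochains, of the kind that appears in Bang's solution of the plank problem \cite{Bang} and in threshold dynamics \cite{EO}.
The passage from triangulations to metrics in \S5 rests on the almost minimal separators of P.~Papasoglu \cite{Pap} and A.~Nabutovsky \cite{Nab}, and on the way H.~Alpert \cite{Al} turns them into a cycle.

We end the Introduction with the consequences of Theorem \ref{thm2} for triangulations.
They are deduced in \S4.

\begin{utt}\label{uttCup}
Let $Y$ be a finite simplicial complex, and let $\alpha_1,\dots,\alpha_n\in H^1(Y;\R)$ have a non-zero product.
Then some vertex of $Y$ belongs to at least $\kappa_n$ simplices of dimension $n$.
In particular, every triangulation of $T^n$ has at least $\kappa_n$ simplices of dimension $n$.
\end{utt}

\begin{utt}\label{uttPer}
Every $\Z^n$-invariant triangulation of $\R^n$, possibly with curved simplices, has at least $\kappa_n/(n+1)$ orbits of $n$-simplices.
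Every singular $n$-cycle of $T^n$ with coefficients in a commutative ring which is not a boundary contains at least $\kappa_n/(n+1)$ distinct simplices.
\end{utt}

The second assertion covers $\Delta$-complexes, and hence the simplicial cell complexes of \cite{AK}.
The next statement needs no periodicity.

\begin{utt}\label{uttRn}
In a triangulation of $\R^n$ by possibly curved simplices of uniformly bounded diameter, some vertex belongs to at least $\kappa_n$ simplices of dimension $n$.
The same is true for every triangulation of a closed $n$-manifold admitting a metric of non-positive sectional curvature.
\end{utt}

\paragraph{2. Basic definitions and main theorems.}
All complexes are locally finite.
A complex is \emph{pure} of dimension $n$ if it is the union of its $n$-simplices.
A map $X\to\R^n$ is called \emph{affine} if it is affine on every simplex.
The norm $|\cdot|_\infty$ is the maximum of the absolute values of the coordinates.

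\begin{df}[degree]
Let $z$ be a possibly infinite simplicial $n$-cycle of $X$ with coefficients in a commutative ring, and let $\varphi\colon X\to\R^n$ be a proper continuous map.
Put $\deg(z,\varphi)=\langle\varphi^*\omega,z\rangle$, where $\omega$ is the standard generator of $H^n_c(\R^n;\Z)$.
\end{df}

The class $\omega$ is the product of the classes dual to the coordinate hyperplanes.
We use two standard properties of the degree.

(D1) If $\psi$ is continuous and $\psi-\varphi$ is bounded, then $\deg(z,\psi)=\deg(z,\varphi)$.
Indeed, the linear homotopy from $\varphi$ to $\psi$ is proper.

(D2) If $\deg(z,\varphi)\neq0$, then $\varphi$ has a zero.
Indeed, the image of $\varphi$ is closed, and $\omega$ has a representative supported in any given neighbourhood of $0$.

\begin{df}[transversal map]
An affine map $b\colon X\to\R^n$ is \emph{transversal} if it has no zeros on the $(n-1)$-skeleton of $X$.
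\end{df}

\begin{thm}\label{thm1}
Let $X$ be a finite pure $n$-dimensional simplicial complex in which every vertex belongs to at most $d$ simplices of dimension $n$.
For every affine map $a\colon X\to\R^n$ and every $\delta>0$ there is a transversal affine map $b\colon X\to\R^n$ such that

{\rm(1)} $|b(x)-a(x)|_\infty\leq\frac12+\delta$ for all $x\in X$;

{\rm(2)} $\vol b(\Delta)\geq1/(d+\delta)$ for every $n$-simplex $\Delta$ with $0\in b(\Delta)$.
\end{thm}

\begin{thm}\label{thm2}
Let $X$ be a simplicial complex, and let $\varphi\colon X\to\R^n$ be a proper continuous map under which the images of simplices have uniformly bounded diameter.
If $\deg(z,\varphi)\neq0$ for some $n$-cycle $z$, then some vertex of $X$ belongs to at least $\kappa_n$ simplices of dimension $n$.
\end{thm}

\begin{cor}\label{corPer}
Let $\Z^n$ act simplicially on $X$, freely on the vertices and with finitely many orbits of simplices.
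Let $\varphi\colon X\to\R^n$ be a continuous equivariant map with $\deg(z,\varphi)\neq0$ for some $n$-cycle $z$.
Then $X$ has at least $\kappa_n/(n+1)$ orbits of $n$-simplices.
\end{cor}

Indeed, such a map satisfies the conditions of Theorem \ref{thm2}, and a vertex belongs to at most $n+1$ simplices from one orbit of $n$-simplices.

\begin{thm}\label{thm3}
Let $M$ be a closed connected oriented Riemannian manifold of dimension $n\geq2$ admitting a map of non-zero degree to $T^n$.
Then
$$\sys M\leq1400\,\sqrt n\,\log n\;(\vol M)^{1/n}.$$
\end{thm}

\begin{rem}
The quotient of the boundary of a cross-polytope by the antipodal map is a simplicial cell decomposition of $\R P^n$ with only $2^n$ simplices of dimension $n$.
So the bound for cycles in Proposition \ref{uttPer} does not extend to arbitrary spaces with a non-zero product of $n$ classes modulo $2$.
\end{rem}

\begin{rem}
Our argument does not pass through the tensor rank of the determinant and gives no bound for that rank.
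We do not know whether the factor $\log n$ in Theorem \ref{thm3} can be removed.
\end{rem}

\paragraph{3. Stable displacements.}
In this section $X$ is a finite pure $n$-dimensional complex with vertex set $V$.
A point $x\in X$ has barycentric coordinates $x_v$, $v\in V$.
For cochains $b\in\R^V$ and $f\in[0,\infty)^V$ put
$$b(x)=\sum_vx_vb_v,\qquad f^x=\prod_vf_v^{x_v},$$
where $0^0=1$.
The inequality of arithmetic and geometric means says that $f^x\leq f(x)$.

\begin{df}[load of a measure]
The \emph{load} $\Lambda(\mu)$ of a finite Borel measure $\mu$ on $X$ is the least number such that
$$\int_Xf^x\,d\mu(x)\leq\Lambda(\mu)\sum_vf_v\qquad\text{for all }f\in[0,\infty)^V.$$
\end{df}

The load plays the part of a first eigenvalue.
The following lemma of Perron--Frobenius type supplies a substitute for the eigenfunction.

\begin{lm}\label{lmPF}
If $\lambda>\Lambda(\mu)$, then there is $f\in(0,\infty)^V$ such that
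$\int_Xx_vf^x\,d\mu\leq\lambda f_v$ for all $v\in V$.
\end{lm}

\begin{proof}
Put $\tau=(\lambda-\Lambda(\mu))/|V|$.
On the open simplex $\{f_v>0,\ \sum f_v=1\}$ the function
$$\int_Xf^x\,d\mu+\tau\sum_v\log f_v$$
is smooth and tends to $-\infty$ at the boundary.
At a point of maximum there is a Lagrange multiplier $\theta$ such that
$$\int_Xx_vf^x\,d\mu+\tau=\theta f_v\qquad\text{for all }v.$$
Summation over $v$ gives $\theta=\int_X f^x\,d\mu+\tau|V|\leq\lambda$.
\end{proof}

The next lemma is the main step.
After a suitable displacement, a measure can be concentrated near a dual cycle with almost no increase of the load.
Moreover, the set of suitable displacements is not small, however strong the concentration is.

\begin{lm}\label{lmStep}
Let $\lambda>\Lambda(\mu)$, $a\in\R^V$ and $\delta>0$.
Let $\rho$ be a continuous probability density on $\R$.
Then there is a compact set $G\subset\R^V$ of Lebesgue measure at least $(2\delta)^{|V|}$ such that every $b\in G$ satisfies
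$$|b-a|_\infty\leq\tfrac12+\delta,\qquad\Lambda\bigl(\rho(b(x))\,\mu\bigr)\leq\lambda.$$
\end{lm}

\begin{proof}
Take $f$ from Lemma \ref{lmPF} and put $\pi_v=\lambda f_v>0$.
Choose a function $\Psi$ with $\Psi'(s)=\int_{-\infty}^s\rho-\frac12$.
Then $|\Psi'|\leq\frac12$ and $\Psi''=\rho$.
Define a convex $C^2$-function $\Phi$ on $\R^V$ and a $C^1$-map $T\colon\R^V\to\R^V$ by
$$\Phi(b)=\int_X\Psi(b(x))\,f^x\,d\mu,\qquad T(b)_v=b_v-\frac1{\pi_v}\frac{\partial\Phi}{\partial b_v}(b).$$
We have $|\partial\Phi/\partial b_v|\leq\frac12\int_X x_vf^x\,d\mu\leq\pi_v/2$, and therefore $|T(b)-b|_\infty\leq\frac12$.

Call $b$ \emph{stable} if the Hessian of $\Phi$ at $b$ does not exceed the diagonal matrix $\Pi$ with entries $\pi_v$.
Explicitly, this means that
\begin{equation}\label{stable}
\int_X\rho(b(x))\,g(x)^2f^x\,d\mu\leq\sum_v\pi_vg_v^2\qquad\text{for all }g\in\R^V.
\end{equation}
Let $G$ be the set of stable $b$ with $|T(b)-a|_\infty\leq\delta$.
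It is closed and $|b-a|_\infty\leq\frac12+\delta$ on it, so it is compact.

We first estimate the measure of $G$.
Let $|c-a|_\infty\leq\delta$.
Since $\Phi$ grows at most linearly, the energy
$$E_c(b)=\frac12\sum_v\pi_v(b_v-c_v)^2-\Phi(b)$$
attains its minimum on $\R^V$.
At a point of minimum the first order condition is $T(b)=c$, and the second order condition is \eqref{stable}.
Thus $T(G)$ is the whole cube $\{|c-a|_\infty\leq\delta\}$.
On $G$ the differential $DT=I-\Pi^{-1}\operatorname{Hess}\Phi$ is conjugate to a symmetric matrix with eigenvalues in $[0,1]$.
By the area formula,
$$(2\delta)^{|V|}\leq\int_G|\det DT|\,db\leq\int_Gdb.$$

It remains to estimate the load.
Let $b\in G$ and $F\in[0,\infty)^V$.
Put $g_v=(F_v/f_v)^{1/2}$.
Then $g(x)^2f^x\geq(g^x)^2f^x=F^x$, and \eqref{stable} gives
$$\int_XF^x\rho(b(x))\,d\mu\leq\sum_v\pi_vg_v^2=\lambda\sum_vF_v.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
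Let $\mu_0$ be the sum of the uniform probability measures on the $n$-simplices of $X$.
The mean value of a barycentric coordinate on an $n$-simplex is $1/(n+1)$.
Hence $\int f^x\,d\mu_0\leq\int f(x)\,d\mu_0\leq\frac d{n+1}\sum f_v$, that is, $\Lambda(\mu_0)\leq d/(n+1)$.
Fix numbers
$$\frac d{n+1}<\lambda_1<\dots<\lambda_n=\frac{d+\delta}{n+1}.$$

Let $a_1,\dots,a_n\in\R^V$ be the coordinates of $a$, and let $B_i\subset\R^V$ be the cube $|b_i-a_i|_\infty\leq\frac12+\delta$.
For $\varepsilon\geq0$ let $D_\varepsilon$ be the set of maps $b\in B_1\times\dots\times B_n$ which send some point of the $(n-1)$-skeleton into $[-\varepsilon,\varepsilon]^n$.
These sets are compact and decrease to $D_0$ as $\varepsilon\to0$.
If $b\in D_0$, then the values of $b$ at the $n$ vertices of some $(n-1)$-simplex are linearly dependent.
So $D_0$ has measure zero.
Put $\gamma=(2\delta)^{|V|}$ and choose $\varepsilon>0$ such that the measure of $D_\varepsilon$ is less than $\gamma^n$.
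Let $\rho$ be a continuous probability density supported in $[-\varepsilon,\varepsilon]$.

We choose $b_1\in B_1,\dots,b_n\in B_n$ in turn so that for every $i$

(a) the measure $\mu_i=\rho(b_1(x))\cdots\rho(b_i(x))\,\mu_0$ has load at most $\lambda_i$;

(b) the section $\{(b_{i+1},\dots,b_n)\colon(b_1,\dots,b_n)\in D_\varepsilon\}$ has measure less than $\gamma^{n-i}$.

\noindent
For $i=n$ condition (b) means that $b\notin D_\varepsilon$.
Suppose that $b_1,\dots,b_{i-1}$ are chosen.
Lemma \ref{lmStep}, applied to $\mu_{i-1}$, $\lambda_i$ and $a_i$, gives a set $G\subset B_i$ of measure at least $\gamma$, all points of which satisfy (a).
If (b) failed for all $b_i\in G$, then by Fubini's theorem the preceding section (for $i=1$, the set $D_\varepsilon$ itself) would have measure at least $\gamma^{n-i+1}$.
This is false, so the required $b_i$ exists.

The map $b=(b_1,\dots,b_n)$ is transversal and satisfies (1).
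Let $\Delta$ be an $n$-simplex with $0\in b(\Delta)$.
The restriction of $b$ to $\Delta$ is injective, since otherwise its zero set would reach $\partial\Delta$.
The cube $[-\varepsilon,\varepsilon]^n$ meets the simplex $b(\Delta)$ and misses its boundary, so it is contained in $b(\Delta)$.
The substitution $y=b(x)$ gives
$$\mu_n(\Delta)=\frac1{\vol b(\Delta)}\int_{b(\Delta)}\rho(y_1)\cdots\rho(y_n)\,dy=\frac1{\vol b(\Delta)}.$$
Let $F_v=1$ at the vertices of $\Delta$ and $F_v=0$ at all other vertices.
Then $F^x=1$ on $\Delta$, and
$$\mu_n(\Delta)\leq\int_XF^x\,d\mu_n\leq(n+1)\lambda_n=d+\delta.$$
This proves (2).
\end{proof}

\paragraph{4. The number of simplices.}
For a simplex with vertices $y_0,\dots,y_n\in[-1,1]^n$, Hadamard's inequality bounds the determinant with rows $(1,y_j)$ by $(n+1)^{(n+1)/2}$.
Therefore a simplex contained in a cube of side $s$ has volume at most $s^n/\kappa_n$.
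The inequality in \eqref{kappa} follows from $n!\geq\sqrt{2\pi n}\,(n/e)^n$ and $(n+1)^{n+1}\leq e(n+1)n^n$.

\begin{proof}[Proof of Theorem \ref{thm2}]
Replace $X$ by the union of its $n$-simplices.
By (D1) we may also replace $\varphi$ by the affine map with the same values at the vertices.
Suppose that every vertex belongs to at most $d$ simplices of dimension $n$.
We have to show that $d\geq\kappa_n$.

Fix $0<\delta<\frac12$.
Let $a=t\varphi$, where $t>0$ is so small that each coordinate of $a$ varies by at most $\delta$ on every simplex.
Then $\deg(z,a)\neq0$.
Let $X_0$ be the union of the $n$-simplices meeting the compact set $a^{-1}([-1,1]^n)$.
This is a finite complex, and it is non-empty by (D2).
Apply Theorem \ref{thm1} to $X_0$.
Extend the resulting map $b$ to an affine map on $X$ by putting $b(v)=a(v)$ at the vertices outside $X_0$.

We have $|b-a|_\infty\leq\frac12+\delta<1$ on $X$.
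By (D1) and (D2) the map $b$ has a zero $x$.
Let $\Delta$ be an $n$-simplex containing $x$.
Since $|a(x)|_\infty<1$, this simplex belongs to $X_0$.
Each coordinate of $b$ varies on $\Delta$ by at most $1+3\delta$.
Consequently
$$\frac1{d+\delta}\leq\vol b(\Delta)\leq\frac{(1+3\delta)^n}{\kappa_n}.$$
Letting $\delta\to0$, we obtain $d\geq\kappa_n$.
\end{proof}

Let $Y$ be a finite complex and $g\colon Y\to T^n$ a continuous map.
Denote by $\widetilde Y\to Y$ the pullback of the covering $\R^n\to T^n$, and by $\tilde g\colon\widetilde Y\to\R^n$ the equivariant lift of $g$.
For an $n$-cycle $z$ of $Y$ and its full preimage $\tilde z$,
\begin{equation}\label{lift}
g_*[z]=\deg(\tilde z,\tilde g)\,[T^n].
\end{equation}
To see this, evaluate both sides on a fundamental cocycle of $T^n$ supported in a small ball, and lift the ball to $\R^n$.

\begin{proof}[Proof of Proposition \ref{uttCup}]
The integral classes span $H^1(Y;\R)$, so by multilinearity we may take the $\alpha_i$ to be integral.
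They define a map $g\colon Y\to T^n$, and $g_*[z]\neq0$ for some real $n$-cycle $z$.
By \eqref{lift}, Theorem \ref{thm2} applies to $\tilde g$.
A vertex of $\widetilde Y$ and its image in $Y$ belong to the same number of $n$-simplices.
\end{proof}

\begin{proof}[Proof of Proposition \ref{uttPer}]
The first assertion is Corollary \ref{corPer} for the triangulating homeomorphism and the fundamental cycle.

For the second, lift the singular simplices to $\R^n$ in all possible ways and replace each lift by the affine simplex with the same vertices.
The linear homotopy is equivariant and compatible with faces, so this does not change the homology class in $T^n$.
The vertex sets of the lifts generate an abstract simplicial complex $X$ with an action of $\Z^n$ and a tautological equivariant affine map $\varphi\colon X\to\R^n$.
Discarding the simplices with a repeated vertex, we obtain an oriented simplicial cycle $z$ of $X$.
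Counting the simplices over a generic point shows that the given class equals $\deg(z,\varphi)[T^n]$.
So Corollary \ref{corPer} applies.
The number of orbits of $n$-simplices of $X$ does not exceed the number of singular simplices in the given cycle.
\end{proof}

\begin{proof}[Proof of Proposition \ref{uttRn}]
For $\R^n$, apply Theorem \ref{thm2} to the triangulating homeomorphism.
For a manifold of non-positive curvature, lift the triangulation to the universal cover.
The inverse of an exponential map of the cover is a $1$-Lipschitz homeomorphism onto $\R^n$, so the first case applies.
\end{proof}

\paragraph{5. The systole of a torus.}
Let $M$ be as in Theorem \ref{thm3}, and let $g\colon M\to T^n$ have non-zero degree.
Rescale the metric so that $\sys M=20$.
Denote by $B(p,r)$ the open ball of radius $r$ with centre $p$.
Call a subset of $M$ \emph{small} if it lies in some $B(p,9)$.
A loop in a small set is contractible in $M$: joining its points to $p$ by shortest paths splits it into loops of length less than $20$.

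Fix a smooth triangulation of $M$.
Polyhedra and piecewise linear functions are understood with respect to this triangulation.
Volumes and gradients are Riemannian.
We write $\vol_j$ for the $j$-dimensional volume; $\vol_0$ is the number of points.

\begin{df}[separator]
Let $Z\subset M$ be a compact polyhedron of dimension at most $j$, where $j\geq1$.
A compact subpolyhedron $Y\subset Z$ of dimension at most $j-1$ is a \emph{separator} of $Z$ if

(1) every connected component of $Z\setminus Y$ is small;

(2) in a triangulation of the pair $(Z,Y)$, every $(j-1)$-simplex of $Y$ is a face of at most two $j$-simplices of $Z$.
\end{df}

Condition (2) does not depend on the triangulation.
Separators exist: embed $Z$ piecewise linearly in a Euclidean space and intersect it with a fine grid of hyperplanes avoiding the vertices.
Fix $0<\varepsilon\leq n^{-n}/2$.
Choose polyhedra
$$M=Z_n\supset Z_{n-1}\supset\dots\supset Z_0\supset Z_{-1}=\emptyset$$
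such that, for $1\leq j\leq n$, the polyhedron $Z_{j-1}$ is a separator of $Z_j$ and $\vol_{j-1}Z_{j-1}$ is within $\varepsilon$ of the infimum over all separators of $Z_j$.
Integrals over $Z_j$ are taken with respect to $\vol_j$.
We estimate the number $|Z_0|$ from both sides.

\begin{lm}\label{lmLow}
$|Z_0|\geq\kappa_n/(2^n(n+1))$.
\end{lm}

\begin{proof}
Let $K$ be a triangulation of $M$ in which all the $Z_j$ are subcomplexes, and let $K'$ be its barycentric subdivision.
Call the components of the sets $Z_j\setminus Z_{j-1}$ \emph{strata}.
Each stratum is small, so the covering $\widetilde M\to M$ defined by $g$ is trivial over it.
Hence $\Z^n$ acts freely, with finitely many orbits, on the set $W$ of lifts of strata.

Label the barycentre of each simplex of $\widetilde K$ by the element of $W$ containing the interior of this simplex.
The label sets of the simplices of $\widetilde K'$ form a simplicial complex $X$ with vertex set $W$ and finitely many orbits of simplices.
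The labelling is a proper equivariant simplicial map $\ell\colon\widetilde K'\to X$.
Choose any equivariant map $W\to\R^n$ and extend it to an affine map $\varphi$ on $X$.
The difference $\varphi\circ\ell-\tilde g$ is periodic, hence bounded.
By (D1) and \eqref{lift},
$$\deg(\ell_*[\widetilde M],\varphi)=\deg([\widetilde M],\tilde g)\neq0.$$
By Corollary \ref{corPer}, it suffices to show that $X$ has at most $2^n|Z_0|$ orbits of $n$-simplices.

An $n$-simplex of $K'$ is a flag $\sigma_0\subset\dots\subset\sigma_n$ of simplices of $K$ with $\dim\sigma_i=i$.
Let $j_i$ be the least $j$ with $\sigma_i\subset Z_j$.
Then $0\leq j_0\leq\dots\leq j_n=n$.
If $j_i=j_{i+1}$, then the union of the interiors of $\sigma_i$ and $\sigma_{i+1}$ is a connected subset of one stratum, and the two corresponding labels coincide in every lift of the flag.
So a flag gives an $n$-simplex of $X$ only if $j_i=i$ for all $i$.
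For such a flag there are at most $|Z_0|$ choices of $\sigma_0$.
By condition (2) there are at most two choices of each subsequent $\sigma_i\subset Z_i$.
\end{proof}

\begin{lm}\label{lmCoarea}
Let $u\colon M\to[0,1]$ be a smooth function with small support.
Then for $1\leq j\leq n$
$$\int_{Z_{j-1}}u\leq\int_{Z_j}|\nabla u|+\varepsilon.$$
\end{lm}

\begin{proof}
Interpolate $u$ linearly on finer and finer edgewise subdivisions of the fixed triangulation.
The interpolants and their differentials converge uniformly on each simplex, and their supports are eventually small.
So it is enough to treat a piecewise linear $u$.

Take a triangulation in which $Z_j$ and $Z_{j-1}$ are subcomplexes and $u$ is affine on simplices.
Let $t\in(0,1)$ differ from the values of $u$ at the vertices, and put
$$Y_t=\bigl(Z_{j-1}\cap\{u\leq t\}\bigr)\cup\bigl(Z_j\cap\{u=t\}\bigr).$$
A component of $Z_j\setminus Y_t$ lies either in $\{u>t\}$ or in a component of $Z_j\setminus Z_{j-1}$, so it is small.
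The set $Z_j\cap\{u=t\}$ meets the $(j-1)$-skeleton of $Z_j$ in dimension at most $j-2$, so condition (2) also holds.
Thus $Y_t$ is a separator of $Z_j$.
By the choice of $Z_{j-1}$,
$$\vol_{j-1}\bigl(Z_{j-1}\cap\{u>t\}\bigr)\leq\vol_{j-1}\bigl(Z_j\cap\{u=t\}\bigr)+\varepsilon.$$
Integrate over $t\in(0,1)$ and apply the coarea formula on the $j$-simplices of $Z_j$.
\end{proof}

\begin{lm}\label{lmBall}
Let $U\colon M\to(0,1]$ be a smooth function with $|\nabla U|\leq LU$ for a constant $L\geq0$.
Then for $p\in M$ and $0\leq r\leq7$
$$\sum_{y\in Z_0,\ \dist(p,y)\leq r}U(y)\leq(L+n)^n\left(\int_{B(p,r+2)}U+\varepsilon\right).$$
\end{lm}

\begin{proof}
Take a smooth function $\chi\colon M\to[0,1]$ with $|\nabla\chi|\leq1$ which equals $1$ on the closed ball of radius $r$ about $p$ and is supported in $B=B(p,r+2)$.
Put $I_j=\int_{Z_j\cap B}U\chi^{n-j}$.
Lemma \ref{lmCoarea} for $u=U\chi^{n-j+1}$ gives $I_{j-1}\leq(L+n)I_j+\varepsilon$.
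Since $L+n\geq2$, it follows that $I_0\leq(L+n)^n(I_n+\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
If $\vol M\geq1$, there is nothing to prove.
Assume that $\vol M<1$.
The set $Z_0$ is non-empty by Lemma \ref{lmLow}.
Let $P$ be a maximal subset of $Z_0$ whose points are at pairwise distances at least $4$.
Lemma \ref{lmBall} with $U=1$ and $r=0$ shows that $\vol B(p,2)\geq n^{-n}-\varepsilon\geq n^{-n}/2$ for $p\in P$.
These balls are disjoint, so $|P|\leq2n^n$.

For $p\in P$ choose a smooth function $d_p$ with $|d_p-\dist(p,\cdot)|\leq1$ and $|\nabla d_p|\leq2$.
Put
$$\beta=\log(4n^n),\qquad U_p=\frac{e^{-\beta d_p}}{\sum_{q\in P}e^{-\beta d_q}}.$$
Then $\sum_pU_p=1$ and $|\nabla U_p|\leq4\beta U_p$.
Let $y\in Z_0$.
By the maximality of $P$, there is $q\in P$ with $d_q(y)\leq5$.
If $\dist(p,y)>7$, then $d_p(y)\geq6$, and hence $U_p(y)\leq e^{-\beta}$.
Since $|P|e^{-\beta}\leq\frac12$, we obtain
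$$\sum_{p\in P,\ \dist(p,y)\leq7}U_p(y)\geq\frac12.$$
Sum this over $y\in Z_0$ and apply Lemma \ref{lmBall} with $r=7$ to each $U_p$.
Together with Lemma \ref{lmLow} this gives
$$\frac{\kappa_n}{2^{n+1}(n+1)}\leq\frac{|Z_0|}2\leq(4\beta+n)^n\bigl(\vol M+2n^n\varepsilon\bigr).$$
Let $\varepsilon\to0$ in the inequality between the outer terms.
For $n\geq2$ we have $4\beta+n\leq10\,n\log n$ and $(2n+2)^{1/n}\leq\sqrt6$.
By \eqref{kappa},
$$(\vol M)^{1/n}\geq\frac1{10e\sqrt6\,\sqrt n\,\log n}\geq\frac1{70\,\sqrt n\,\log n}.$$
Since $\sys M=20$, the theorem follows.
\end{proof}

\end{document}
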